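\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\trans{^{\mathrm{T}}}
\def\eps{\epsilon}
\def\mat#1{\begin{pmatrix}#1\end{pmatrix}}
\allowdisplaybreaks

\title{Orientations of the cubic lattice with a source and a sink:
deconfinement in three-dimensional ice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the orientations of a finite region of $\Z^3$ in which every vertex has out-degree~3. We prove that raising the out-degree of one vertex to 4 and lowering that of another to 2 reduces their number by a factor of at most 256, whatever the region and the two vertices. In physical terms, the monopoles of the ice model on the cubic lattice are deconfined. In infinite volume, the ratio for two vertices at distance $r$ is within $O(1/r)$ of its limit. We deduce that a random balanced orientation has long trails, and that its correlations are not $o(r^{-3})$. The main new tool is an infrared bound obtained from polynomials with the half-plane property.
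\end{abstract}

\section{Introduction}\label{s:intro}

Let $\Lambda$ be a finite set of vertices of the cubic lattice $\Z^3$, and let $E_\Lambda$ be the set of edges with at least one end in $\Lambda$. In an orientation of $E_\Lambda$, the \textit{imbalance} of $v\in\Lambda$ is its out-degree minus its in-degree. Write $N(\Lambda,b)$ for the number of orientations with imbalances $b=(b_v)_{v\in\Lambda}$. The orientations with $b=0$ are called \textit{balanced}. They are the Eulerian orientations of the graph formed by contracting the complement of $\Lambda$ to one vertex, and they are the states of the \textit{ice model} on~$\Lambda$.

Our aim is to find how the count changes when a source and a sink are introduced far from each other. Isaev, Iyer and McKay~\cite{IIM} enumerated orientations by their imbalances in graphs with $n$ vertices, strong expansion and degrees at least $n^{1/3+\varepsilon}$. For Eulerian orientations, Isaev, McKay and Zhang~\cite{IMZ} reached polylogarithmic degrees. Both papers show that a Cauchy integral is dominated by a small region in which it is nearly Gaussian. This fails when the degrees are bounded. There the classical results concern the exponential growth rate~\cite{Pauling,Lieb,Schrijver,BBC}, which does not detect a change at two vertices.

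Physicists predict that in three dimensions the Gaussian behaviour survives at large distances. The ice model should then be in a \textit{Coulomb phase}: a source and a sink can be separated at bounded cost, their interaction at distance $r$ has order $1/r$, and the correlations between edges have order $r^{-3}$. See~\cite{HKMS,Henley}, and~\cite{HFB} for the cubic lattice. The first property is called \textit{deconfinement}. It is false for the square lattice, where Ryan~\cite{Ryan} proved polynomial decay of the corresponding correlation. The closest rigorous result that we know is Taggi's theorem~\cite{Taggi} on the analogous property of perfect matchings of $\Z^d$ for $d\ge3$; see also~\cite{QT}. We prove deconfinement for the ice model. Let $\delta_u$ denote the indicator of the vertex~$u$.

\begin{theorem}\label{t:main}
For every finite $\Lambda\subset\Z^3$ and all $u,v\in\Lambda$,
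\[
 N(\Lambda,2\delta_u)\ge\tfrac1{16}\,N(\Lambda,0)
 \qquad\text{and}\qquad
 N(\Lambda,2\delta_u-2\delta_v)\ge\tfrac1{256}\,N(\Lambda,0).
\]
\end{theorem}

We also bound the interaction by the predicted power of the distance.

\begin{theorem}\label{t:coulomb}
The limit $\rho(x):=\lim_{\Lambda\uparrow\Z^3}N(\Lambda,2\delta_0-2\delta_x)/N(\Lambda,0)$ exists. There are positive constants $\rho_\infty$ and $C$ such that, for all $x\ne0$,
\[
 \rho_\infty\le\rho(x)\le\rho_\infty+C/|x|.
\]
\end{theorem}

Two applications to random orientations appear in Section~\ref{s:random}. One shows that a random trail reaches the boundary with probability at least $\frac1{12}$. The other shows that correlations cannot decay faster than the predicted rate $r^{-3}$. We do not prove a Gaussian scaling limit, and our argument does not cover the tetrahedral lattices of water ice.

Long-range order of this kind is usually derived from the infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS}. Their method needs a Gaussian factor in the interaction across a plane. Here an edge contributes a kernel of rank two, which has no such factor. We reflect instead in a plane of vertices. The resulting quadratic form is not positive on all vectors, but it is nonnegative on polynomials with the half-plane property. That is enough to bound the gradient of a correlation function in one direction (Lemma~\ref{l:infrared}). We then combine the bounds for different directions with inequalities at short distances. As in the work of Kennedy, Lieb and Shastry~\cite{KLS}, the proof ends with a numerical comparison. Its margin is small, so we give the integrals in closed form.

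Section~\ref{s:spin} expresses the counts through a spin model. We prove Theorems~\ref{t:main} and~\ref{t:coulomb} in Section~\ref{s:enum}. Two technical lemmas are deferred to the Appendix.

Throughout, $\eps_1,\eps_2,\eps_3$ are the unit vectors, the third direction is \textit{vertical}, and an edge is identified with its midpoint. We put $Z:=N(\Lambda,0)$.

\section{A spin model for orientations}\label{s:spin}

By Cauchy's formula,
\begin{equation}\label{cauchy}
 N(\Lambda,b)=\int e^{-i\sum_v b_v\theta_v}\prod_{uv\in E_\Lambda}2\cos(\theta_u-\theta_v)\,d\theta,
\end{equation}
where $d\theta$ is the uniform probability measure on $[-\pi,\pi]^\Lambda$ and $\theta_v=0$ outside $\Lambda$. When $b=0$, we may instead give the outside angles any common value $\alpha$. We will use $\alpha=0$ and $\alpha=\pi/4$.

Expand each cosine as $\cos\theta_u\cos\theta_v+\sin\theta_u\sin\theta_v$. Give the edge $e=uv$ the \textit{spin} $\sigma_e=1$ if the first term is chosen, and $\sigma_e=-1$ otherwise. Integration over $\theta_v$ gives $\frac1{16}w_v$, where
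\[
 w_v=\begin{cases}
 5,&\text{if the six spins at $v$ are equal;}\\
 1,&\text{if exactly two or four of them are $-1$;}\\
 0,&\text{otherwise.}
 \end{cases}
\]
This is the even-subgraph expansion of Nagle~\cite{Nagle} and of Borb\'enyi and Csikv\'ari~\cite{BC}. It defines probability measures proportional to $\prod_{v\in\Lambda}w_v$. For $\alpha=0$ the edges leaving $\Lambda$ have spin 1, and we write $\E^+_\Lambda$ for expectation. For $\alpha=\pi/4$ their spins are free, and we write $\E^0_\Lambda$. Define
\[
 \E_\Lambda:=\tfrac12(\E^+_\Lambda+\E^0_\Lambda),\qquad
 G_\Lambda(e,f):=\E_\Lambda\,\sigma_e\sigma_f,\qquad
 \sigma_v:=\tfrac18\sum_{e\ni v}\sigma_e .
\]

The factor $\cos(\theta_u-\theta_v)$ is the bilinear form of the identity matrix $I$, evaluated at $(\cos\theta_u,\sin\theta_u)$ and $(\cos\theta_v,\sin\theta_v)$. The matrices
\[
 S:=\mat{1&0\\0&-1},\qquad F:=\mat{0&1\\1&0},\qquad R:=\mat{0&-i\\i&0}
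\]
similarly give $\cos(\theta_u+\theta_v)$, $\sin(\theta_u+\theta_v)$ and $i\sin(\theta_u-\theta_v)$. A symbol such as $\langle F_eF_f\rangle_\alpha$ denotes $Z^{-1}$ times the integral for $b=0$, with the indicated matrices replacing $I$ on the indicated edges. Inserting $S_e$ multiplies by $\sigma_e$. Shifting all angles by $\pi/4$ exchanges $S$ and $F$ up to sign, so for $e\ne f$,
\begin{equation}\label{rotate}
 \langle F_eF_f\rangle_0=\E^0_\Lambda\,\sigma_e\sigma_f,\qquad
 \langle F_eF_f\rangle_{\pi/4}=\E^+_\Lambda\,\sigma_e\sigma_f .
\end{equation}

A \textit{marking} labels every half-edge of $E_\Lambda$ as \textit{in} or \textit{out}, with three of each at every vertex of $\Lambda$. An edge is \textit{ordinary} if its halves have different marks. Let $N_\Lambda(e,f)$ count the markings in which both halves of $e$ are in, both halves of $f$ are out, and all other edges are ordinary.

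\begin{lemma}\label{l:counts}
Let $u,v\in\Lambda$ be distinct, and let $e,f\in E_\Lambda$ be distinct.
\begin{itemize}\itemsep=0pt
\item[(a)] $N(\Lambda,2\delta_u)=Z\,\E^+_\Lambda\sigma_u$ and $N(\Lambda,2\delta_u-2\delta_v)=2Z\,\E_\Lambda\sigma_u\sigma_v$.
\item[(b)] $G_\Lambda(e,f)=2N_\Lambda(e,f)/Z$.
\item[(c)] If $e$ and $f$ meet at $v$, then $G_\Lambda(e,f)$ is the probability that exactly one of them leaves $v$ in a uniform random balanced orientation.
\end{itemize}
\end{lemma}
\begin{proof}
By the symmetry $\theta\mapsto-\theta$, the exponential in~\eqref{cauchy} can be replaced by $\cos2\theta_u$ in the first case of (a), and by $\cos2\theta_u\cos2\theta_v+\sin2\theta_u\sin2\theta_v$ in the second. A shift by $\pi/4$ turns the sines into cosines. Part (a) now follows from
\[
 \int_{-\pi}^\pi\cos2\theta\,\cos^{6-j}\theta\,\sin^j\theta\,d\theta
 =\frac{6-2j}8\int_{-\pi}^\pi\cos^{6-j}\theta\,\sin^j\theta\,d\theta .
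\]
By~\eqref{rotate}, $2G_\Lambda(e,f)=\langle S_eS_f\rangle_0+\langle F_eF_f\rangle_0$. So $ZG_\Lambda(e,f)$ is obtained by replacing the factors of $e=xy$ and $f=x'y'$ by the single factor $2\cos(\theta_x+\theta_y-\theta_{x'}-\theta_{y'})$. This gives $N_\Lambda(e,f)+N_\Lambda(f,e)$, and reversing all marks shows that the two terms are equal. For (c), reverse the marks of the halves of $e$ and $f$ at~$v$.
\end{proof}

\subsection{Correlation inequalities}

Write $\sigma_A=\prod_{e\in A}\sigma_e$. The Griffiths inequalities~\cite{KS} say that a measure proportional to $\exp\sum_AJ_A\sigma_A$, with all $J_A\ge0$, satisfies $\E\sigma_A\ge0$ and $\E\sigma_A\sigma_B\ge\E\sigma_A\,\E\sigma_B$. In particular, $\E\sigma_A$ increases with every~$J_B$.

\begin{lemma}\label{l:griffiths}
As $\Lambda\uparrow\Z^3$, the expectations $\E^+_\Lambda,\E^0_\Lambda,\E_\Lambda$ and the function $G_\Lambda$ have limits $\E^+,\E^0,\E$ and $G$, invariant under the symmetries of $\Z^3$. Put $m:=\E^+\sigma_e$. Then
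\[
 \E^+_\Lambda\sigma_e\ge m,\qquad
 \limsup_{|e-f|\to\infty}G(e,f)\le m^2,\qquad
 G(e,f')\ge G(e,f)\,G(f,f')\ge0 .
\]
\end{lemma}
\begin{proof}
The indicator that six spins are equal is a nonnegative combination of products $\sigma_A$. The parity condition in $w_v$, and the conditions $\sigma_e=1$, are limits as some $J_A\to\infty$. So the Griffiths inequalities apply. They show that $\E^0_\Lambda\sigma_A\le\E^+_\Lambda\sigma_A$, that the left side increases with $\Lambda$, and that the right side decreases. This gives the limits and the first inequality.

If $\Lambda$ and $\Lambda'$ are well separated cubes around $e$ and $f$, then
\[
 G(e,f)\le\E^+_{\Lambda\cup\Lambda'}\sigma_e\sigma_f=\E^+_\Lambda\sigma_e\;\E^+_{\Lambda'}\sigma_f,
\]
which gives the second. The third holds for $\E^+$ and $\E^0$ separately. It passes to their average because each factor is at least as large under $\E^+$ as under~$\E^0$.
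\end{proof}

A \textit{mirror} is a plane $x_i=c$ with $2c\in\Z$, or a plane $x_i\pm x_j=c$ with $c\in\Z$. A bar over an edge denotes its reflection. Part (a) below is an inequality of the type found by Messager and Miracle-Sol\'e~\cite{MMS}; a closely related version for perfect matchings is in~\cite{HLRU}. For an orientation, let $j_e=\pm1$ according as $e$ points in the positive or negative coordinate direction, and put $J_i(v):=\frac12(j_{v+\eps_i/2}+j_{v-\eps_i/2})$. Expectations of these variables refer to a uniform random balanced orientation.

\begin{lemma}\label{l:mirror}\leavevmode
\begin{itemize}\itemsep=0pt
\item[(a)] If $e$ and $f$ lie in the same closed half-space bounded by a mirror, then $G(e,\bar f)\le G(e,f)$.
\item[(b)] If $\Lambda$ is a cube centred at $0$, then $-\E\,J_i(0)J_i(\eps_3)\le\frac14\Prob(J_i(0)\ne0)$ for $i=1,2$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), we can assume that $e\ne f$ and that neither is on the mirror. Take a large symmetric $\Lambda$. Given a marking, let $D$ be the set of half-edges on the side of $e$ whose mark differs from that of their reflection. We compare $N_\Lambda(e,f)$ and $N_\Lambda(e,\bar f)$ with $D$ fixed, and with all marks outside $D\cup\bar D$ fixed. In both counts, exactly one half $h_e$ of $e$ and one half $h_f$ of $f$ lie in $D$, while the other halves are in and out respectively.

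The marks on $D$ determine those on $\bar D$. They must be equally divided between in and out at each vertex of $\Lambda$ off the mirror, and opposite on the two halves of each edge contained in $D$. No condition on them arises at the mirror. The only difference between the counts is that $(h_e,h_f)$ is marked (in, out) for $N_\Lambda(e,f)$, and (in, in) for $N_\Lambda(e,\bar f)$.

Pair up the half-edges of $D$ at each vertex of $\Lambda$ off the mirror, and call a marking \textit{compatible} if paired half-edges have opposite marks. All admissible markings are compatible with equally many pairings, so we may fix the pairing. It divides $D$ into trails, each of which has two compatible markings. If $h_e$ and $h_f$ are on different trails, the two counts are equal. If they are the ends of one trail, their marks are opposite. This proves (a).

For (b), apply the same construction to balanced orientations and the mirror $x_i=0$. For $v\in\Lambda$ on the mirror, $J_i(v)\ne0$ exactly when a trail ends at $v$. Averaging over the directions of the trails shows that $-\E J_i(0)J_i(v)$ is the probability that a trail joins $0$ to $v\ne0$. For the four neighbours of $0$ on the mirror, these events are disjoint and equally likely.
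\end{proof}

Let $r$ be of the form $\pm\eps_i$ or $\pm\eps_i\pm\eps_j$ with $i\ne j$. The mirrors perpendicular to $r$ are at spacing $|r|/2$. Reflecting $f$ in the first of them at or beyond $f$, and then in the next, we obtain
\begin{equation}\label{move}
 G(e,f+r)\le G(e,f)\qquad\text{whenever }(f-e)\cdot r\ge0 .
\end{equation}

\subsection{Correlations at short distances}

Let $e_0:=-\frac12\eps_3$ be the edge below the origin. For $z\in\Z^3$, $x\in\Z+\frac12$ and $y\in\Z$, define
\begin{gather*}
 \Gamma(z):=G(e_0,e_0+z),\qquad H(x,y):=G\bigl(e_0,(x,y,0)\bigr),\\
 p:=\Gamma(0,0,1),\quad q:=H(\tfrac12,0),\quad X:=H(\tfrac12,1),\quad
 X':=\Gamma(1,0,1),\quad Y:=\Gamma(1,0,0).
\end{gather*}
If $a$ and $a'$ are horizontal edges at the origin, then by symmetry $G(a,a'+\eps_3)$ equals $Y$, $X'$ or $X$ according as $a$ and $a'$ are equal, opposite or perpendicular.

\begin{lemma}\label{l:local}\leavevmode
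\begin{itemize}\itemsep=0pt
\item[(a)] We have $p+4q=3$ and $\frac12\le p\le\frac35$. The four horizontal spins at a vertex are equal with probability $(2+p)/4$.
\item[(b)] $X\ge\frac9{25}$, $X'\le X$, and $\Gamma(x,y,0)\le X$ whenever $|x|+|y|\ge2$.
\item[(c)] $3X-2Y\ge\frac12-\frac{17}{32}p$.
\end{itemize}
\end{lemma}
\begin{proof}
Lemma~\ref{l:counts}(c) gives $p+4q=3$. The mirror $x_1=x_3$ gives $p\le q$ and $X'\le X$. Hence $p\le\frac35\le q$, and $X\ge q^2\ge\frac9{25}$ by Lemma~\ref{l:griffiths}. The mirror $x_1-x_3=1$ gives $\Gamma(1,1,0)\le X$, and the rest of (b) follows from~\eqref{move}.

The squared sum of the six spins at a vertex is 36 or 4, and has mean 24. So all six are equal with probability $\frac58$. The squared sum of the four horizontal spins has mean $4+4p+8q=10+2p$. It equals 4 when the vertical spins differ, which has probability $(1-p)/2$, and otherwise it is 0 or 16. Thus it is 16 with probability $(2+p)/4$. Since this is at least $\frac58$, we get $p\ge\frac12$.

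For (c), let $\Lambda$ be a large cube centred at $0$, and consider the orientations with imbalances $2\delta_0-2\delta_{\eps_3}$. For a horizontal edge $a$ at $0$, let $x_a$ indicate that $a$ leaves $0$, and let $y_a$ indicate that $a+\eps_3$ enters $\eps_3$. Reversing one mark at each of the two vertices shows that the sum of $x_ay_{a'}$ over these orientations is $N_\Lambda(a,a'+\eps_3)$. Put
\[
 \Delta:=\frac1{16}\sum_ax_a\sum_ay_a-\frac9{16}\sum_{a\in\{\eps_1/2,\,\eps_2/2\}}(x_a-x_{-a})(y_a-y_{-a}).
\]
By Lemma~\ref{l:counts}(b), as $\Lambda\uparrow\Z^3$,
\[
 \frac2Z\sum\Delta\;\to\;\tfrac14(Y+X'+2X)-\tfrac94(Y-X')\;\le\;3X-2Y .
\]

Suppose first that the edge between $0$ and $\eps_3$ points downwards. Then at most one $x_a$ and at most one $y_a$ vanish, so $\Delta\ge0$. If it points upwards, reverse it. This is a bijection onto the $Z/2$ balanced orientations in which it points downwards. Let $\iota$ and $\iota'$ indicate that $J_3(0)\ne0$ and $J_3(\eps_3)\ne0$ in the new orientation. Then
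\[
 \Delta=\tfrac1{16}(3-\iota)(3-\iota')+\tfrac9{16}\sum_{i=1,2}J_i(0)J_i(\eps_3).
\]
This expression is unchanged by reversing all edges, so we may average it over all balanced orientations. We have $(3-\iota)(3-\iota')\ge8-2\iota-2\iota'$, and $\Prob(J_i(v)\ne0)\to p$ for all $i$ and $v$. By Lemma~\ref{l:mirror}(b), the average is at least $\frac1{16}(8-4p)-\frac9{32}p-o(1)$, which proves (c).
\end{proof}

\section{Enumeration}\label{s:enum}

By Lemmas~\ref{l:counts} and~\ref{l:griffiths}, our task is to show that $G$ stays away from zero at large distances.

\subsection{An infrared bound}

Identify $\Z^2$ with the plane $x_3=0$. For $v\in\Z^2$, define
\[
 K(v):=\E\,(\sigma_{\eps_3/2}-\sigma_{-\eps_3/2})(\sigma_{v+\eps_3/2}-\sigma_{v-\eps_3/2})
 =2\bigl(\Gamma(v,0)-\Gamma(v,1)\bigr).
\]
Then $K(0)=2-2p$, and $K\ge0$ by~\eqref{move}.

\begin{lemma}\label{l:infrared}
We have $\sum_{v\ne0}K(v)\le\frac45(2+p)$.
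\end{lemma}
\begin{proof}
Let $\Lambda$ be a large cube centred at $0$, put $\Lambda_0:=\Lambda\cap\Z^2$, and fix $\alpha\in\{0,\pi/4\}$. Define
\[
 \Psi(t):=\int\prod_{v\in\Lambda_0}\bigl(\cos\theta_{v+\eps_3}+t_v\sin\theta_{v+\eps_3}\bigr)\prod_{xy}\cos(\theta_x-\theta_y)\,d\theta,
\]
where $xy$ runs over the edges of $E_\Lambda$ with both ends above the plane. An edge leaving $\Lambda$ contributes a positive multiple of $\cos\theta_x+t\sin\theta_x$ with $t\in\{0,1\}$. So $\Psi$ has the half-plane property, by Lemma~\ref{l:hpp}(a). We also write $\Psi$ for its vector of coefficients in $(\mathbb R^2)^{\otimes\Lambda_0}$.

Let $\tau$ be the configuration of spins on the edges in the plane. Given $\tau$, the weight $w_v$ is a matrix $M_v$ indexed by the spins above and below $v$. By symmetry, the probability of $\tau$ is
\begin{equation}\label{tau}
 \gamma_\tau\,\Psi\trans\Bigl(\,\bigotimes_{v\in\Lambda_0}M_v\Bigr)\Psi,
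\end{equation}
where $\gamma_\tau\ge0$ collects the normalisation and the boundary factors in the plane. Inserting $F$ on the edge above or below $v$ replaces $M_v$ by $FM_v$ or $M_vF$. Put $M'_v:=i(FM_v-M_vF)$. According to the number of horizontal spins at $v$ that equal $-1$, we have
\[
\begin{array}{c|cccc}
 &0&1\text{ or }3&2&4\\\hline
 M_v&\operatorname{diag}(5,1)&F&I&\operatorname{diag}(1,5)\\
 M'_v&4R&0&0&-4R
\end{array}
\]

At each $v$ whose horizontal spins are equal, introduce a variable $\eta_v=\pm1$ and replace $M_v$ in~\eqref{tau} by
\[
 \tfrac12\bigl(M_v+\tfrac{\sqrt5}4\,\eta_vM'_v\bigr).
\]
At the other vertices put $\eta_v=0$. In the notation of Lemma~\ref{l:hpp}(b), the new matrix is a positive multiple of $L(\pm1/\sqrt5)$ or $L(\pm\sqrt5)$, while $I=\frac12(L(1)+L(-1))$. By that lemma, every pair $(\tau,\eta)$ receives a nonnegative weight. Summing over $\eta$ recovers~\eqref{tau}, so the weights form a probability measure.

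Multiplying by $\eta_v$ and summing over it replaces $M_v$ by $\frac{\sqrt5}4M'_v$. Hence, for $u\ne v$, the mean of $\eta_u\eta_v$ is
\[
 -\tfrac5{16}\bigl\langle(F_{u+\eps_3/2}-F_{u-\eps_3/2})(F_{v+\eps_3/2}-F_{v-\eps_3/2})\bigr\rangle_\alpha .
\]
Now average over the two values of $\alpha$ and let $\Lambda\uparrow\Z^3$. By~\eqref{rotate}, the mean of $\eta_u\eta_v$ tends to $-\frac5{16}K(u-v)$. By Lemma~\ref{l:local}(a), the mean of $\eta_v^2$ tends to $(2+p)/4$. Since $(\sum_{v\in U}\eta_v)^2\ge0$, every finite $U\subset\Z^2$ satisfies
\[
 \sum_{u,v\in U,\ u\ne v}K(u-v)\le\tfrac45(2+p)\,|U| .
\]
The lemma follows on taking $U$ to be a large square.
\end{proof}

In particular, $\hat K(k):=\sum_vK(v)e^{-ik\cdot v}$ is continuous and at most~3.

\subsection{The spectral representation}\label{s:spectral}

We use the standard construction of a transfer operator by reflection positivity; see~\cite{ADC} for similar uses in the Ising model. For functions $\varphi,\varphi'$ of finitely many spins at height at least $-\frac12$, put $(\varphi,\varphi'):=\E\,\varphi^*\varphi'$. Here $\varphi^*$ is the complex conjugate of the reflection of $\varphi$ in the plane $x_3=-\frac12$. In a symmetric region, under either $\E^+_\Lambda$ or $\E^0_\Lambda$, the two sides are independent and identically distributed given the spins at height $-\frac12$. So this form is positive semidefinite and defines a Hilbert space.

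Translation by $\eps_3$ induces a symmetric operator $T$. It is a contraction, since $\|T^n\varphi\|$ is bounded and log-convex in $n$. Horizontal translations induce unitary operators commuting with $T$. We diagonalise these operators together, so that $T$ acts as $\lambda\in[-1,1]$ and translation by $v\in\Z^2$ acts as $e^{ik\cdot v}$, with $k\in(-\pi,\pi]^2$. Let $dk$ be the uniform probability measure, and write
\[
 c_i:=\cos(k_i/2),\qquad s_i:=|\sin(k_i/2)| .
\]

Let $\mu$ and $\nu$ be the spectral measures of the vectors
\[
 \xi:=\sigma_{e_0}\qquad\text{and}\qquad g:=\sigma_{\eps_1/2}-\sigma_{-\eps_1/2}.
\]
Then $\Gamma(v,n)=\int\lambda^{|n|}e^{ik\cdot v}\,d\mu$. Consequently,
\begin{equation}\label{mubound}
 \int\beta(k)\,2(1-\lambda)\,d\mu=\int\beta(k)\hat K(k)\,dk
 \qquad\text{for every Borel function }\beta\ge0 .
\end{equation}
Applying this identity in a different direction controls~$\nu$.

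\begin{lemma}\label{l:nu}
If $\beta(k)\ge0$ is a Borel function that vanishes when $k_1=\pi$, then
\[
 \int\beta(k)\,\frac4{1-\lambda^2}\,d\nu\le\int\beta(k)\,\frac{1+c_1}{2c_1}\,\hat K(k_2,0)\,dk .
\]
\end{lemma}
\begin{proof}
For $x\in\Z^3$, let $C(x)$ be the expected product of $g$ and its translate by $x$. By symmetry,
\[
 C(x)=2\Gamma(x_2,x_3,x_1)-\Gamma(x_2,x_3,x_1+1)-\Gamma(x_2,x_3,x_1-1).
\]
The numbers $\lambda^{|n|}$ are the Fourier coefficients of the Poisson kernel $P_\lambda(t)=(1-\lambda^2)/(1-2\lambda\cos t+\lambda^2)$, understood as a point mass at $0$ or $\pi$ when $\lambda=\pm1$. With $y=(1-\lambda)/(1+\lambda)$, we have
\[
 \frac{(2-2\cos k_1)P_\lambda(k_1)}{2(1-\lambda)}=\frac{s_1^2(1+y)}{s_1^2+c_1^2y^2}\le\frac{1+c_1}{2c_1},
\]
where the inequality reduces to $(1-c_1-c_1y)^2\ge0$. So by~\eqref{mubound}, $C$ is the Fourier transform of a positive measure $\Sigma$ on $(-\pi,\pi]^3$ which, away from $k_1=\pi$, has density at most $\frac{1+c_1}{2c_1}\hat K(k_2,k_3)$.

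On the other hand, $C(v,n)=\int\lambda^{|n|-1}e^{ik\cdot v}\,d\nu$ for $n\ne0$. It suffices to treat continuous $\beta$ vanishing near $k_1=\pi$. For $0<r<1$, summing over odd $n$ with weights $2r^{|n|}$ gives
\[
 \int\beta\,\frac{4r}{1-r^2\lambda^2}\,d\nu
 =\int\beta\,\bigl(P_r(k_3)-P_{-r}(k_3)\bigr)\,d\Sigma
 \le\int\beta\,P_r(k_3)\,d\Sigma .
\]
Now apply the bound on the density and let $r\to1$.
\end{proof}

\begin{lemma}\label{l:decay}
There is a constant $G_\infty$ such that $0\le G(e,f)-G_\infty=O\bigl(1/(1+|e-f|)\bigr)$.
\end{lemma}
\begin{proof}
By~\eqref{move}, $\phi(n):=\Gamma(0,0,n)$ decreases to a limit $G_\infty$. Also, for $\|v\|_\infty\le n$,
\[
 \phi(3n)\le\Gamma(n,n,n)\le\Gamma(v,n)\le\phi(n).
\]
The function $v\mapsto\Gamma(v,n)-\Gamma(v,6n)$ is nonnegative. Its Fourier transform is $O(n)$, by~\eqref{mubound} and $|\lambda^n-\lambda^{6n}|\le5n(1-\lambda)$. Hence its sum is $O(n)$. Keeping the terms with $\|v\|_\infty\le n$, we get $\phi(3n)-\phi(6n)=O(1/n)$. Summing over $n,2n,4n,\ldots$ gives $\phi(n)-G_\infty=O(1/n)$.

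For general edges, put $x:=f-e$ and assume by symmetry that $x_3=\|x\|_\infty$. A horizontal edge is a mirror image of each of the two vertical edges at one of its ends. So if $x_3\ge\max(|x_1|,|x_2|)+3$, Lemma~\ref{l:mirror}(a) places $G(e,f)$ between two values of $\Gamma$ whose arguments differ from $x$ by at most 1 in each coordinate. By~\eqref{move}, moving $f$ far upwards does not increase $G$, whence $G(e,f)\ge G_\infty$. Moving $f$ horizontally until $|x_1|,|x_2|\le\frac12$ does not decrease $G$, whence $G(e,f)\le\phi(\lfloor x_3\rfloor-1)$ for $x_3\ge4$.
\end{proof}

\subsection{Long-range order}

\begin{lemma}\label{l:order}
We have $G_\infty>\frac1{128}$.
\end{lemma}
\begin{proof}
For $i=1,2$, put $\psi_i:=\frac12(\sigma_{\eps_i/2}+\sigma_{-\eps_i/2})$. Define
\[
 \psi:=\tfrac12(\psi_1+\psi_2),\qquad Q:=\tfrac12(\psi_1-\psi_2),\qquad W(k):=c_1^2c_2^2 .
\]
We estimate $(\xi,W\psi)$ in two ways. Since $c_i^2=\frac12(1+\cos k_i)$, Lemma~\ref{l:griffiths} gives
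\begin{equation}\label{lower}
 (\xi,W\psi)=(\xi,W\psi_1)=\tfrac38(q+X)+\tfrac18\bigl(H(\tfrac32,0)+H(\tfrac32,1)\bigr)\ge\frac{3+p}8\,(q+X).
\end{equation}

For the upper bound, write $1=\chi_0+\chi_1+\chi_2$. Here $\chi_0$ is the indicator of $k=0$. For $k\ne0$, the function $\chi_1$ equals $1$, $\frac12$ or $0$ according as $|k_1|$ is greater than, equal to or less than $|k_2|$. By the mean ergodic theorem and Lemma~\ref{l:decay}, $(\xi,\chi_0\psi)=G_\infty$. Using $\psi=\psi_1-Q=\psi_2+Q$ and the symmetry between the horizontal directions, we find
\begin{equation}\label{split}
 (\xi,W\psi)=G_\infty+2(\xi,\chi_1W\psi_1)+\bigl(\xi,(\chi_2-\chi_1)WQ\bigr).
\end{equation}

We begin with the last term. Expanding $W$ and $W^2$ and applying Lemma~\ref{l:local}(b), we have
\begin{gather*}
 \int W\,d\mu\le\frac{1+2Y+X}4,\qquad
 \int W^2\,d\mu\le\frac{9+24Y+31X}{64},\\
 \|Q\|^2=\frac{Y+X'-2X}4\le\frac{Y-X}4 .
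\end{gather*}
So the last term of~\eqref{split} is at most
\begin{equation}\label{Qterm}
 \|W\xi\|\,\|Q\|\le\tfrac19\|W\xi\|^2+\tfrac94\|Q\|^2\le\frac{9+24Y+31X}{576}+\frac9{16}(Y-X).
\end{equation}

Next, $\sigma_{\eps_1/2}=e^{ik_1}\sigma_{-\eps_1/2}$, so $2\psi_1=-i\cot(k_1/2)\,g$ where $k_1\ne0$. The Cauchy--Schwarz inequality and the inequality of the means give
\[
 2|(\xi,\chi_1W\psi_1)|\le\int\chi_1\frac W{4s_1}(1-\lambda^2)\,d\mu
 +\int\chi_1\frac{Wc_1^2}{4s_1}\cdot\frac4{1-\lambda^2}\,d\nu .
\]
In the first integral, use $1-\lambda^2\le2(1-r)(1-\lambda)+r^2$ with $r=s_1c_1^2$, followed by~\eqref{mubound}. In the second, use Lemma~\ref{l:nu}. With
\begin{equation}\label{ABdef}
 A(k):=\frac W4\Bigl(\frac1{s_1}-c_1^2\Bigr),\qquad B(k):=\frac{Wc_1(1+c_1)}{8s_1},
\end{equation}
the result is
\[
 2|(\xi,\chi_1W\psi_1)|\le\int\chi_1\bigl(A\hat K(k)+B\hat K(k_2,0)\bigr)\,dk+\frac14\int\chi_1Ws_1c_1^4\,d\mu .
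\]
We have $s_1c_1^4\le16/(25\sqrt5)<0.288$ and $\int\chi_1W\,d\mu\le\frac12\int W\,d\mu$. Therefore Lemmas~\ref{l:infrared} and~\ref{l:integrals} give
\begin{equation}\label{mainterm}
 2|(\xi,\chi_1W\psi_1)|\le0.1183\,(2-2p)+0.0984\cdot\tfrac45(2+p)+0.009\,(1+2Y+X).
\end{equation}

Substitute~\eqref{lower}, \eqref{Qterm} and~\eqref{mainterm} into~\eqref{split}, and put $q=(3-p)/4$. The coefficient of $Y$ in the resulting lower bound exceeds $-0.6222$, and that of $X$ exceeds $\frac p8+0.8746$. Since $X,Y\ge0$,
\[
 G_\infty\ge\frac{9-p^2}{32}-0.418665+0.15788\,p+0.3111\,(3X-2Y)+\Bigl(\frac p8-0.0587\Bigr)X .
\]
By Lemma~\ref{l:local}, we have $3X-2Y\ge\frac12-\frac{17}{32}p$, $X\ge0.36$ and $\frac p8>0.0587$. Hence
\[
 G_\infty\ge-0.003+0.0376\,p-\frac{p^2}{32}.
\]
The right side is concave, and exceeds $0.0079>\frac1{128}$ at both $p=\frac12$ and $p=\frac35$.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:main} and~\ref{t:coulomb}}

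\begin{proof}[Proof of Theorem~\ref{t:main}]
Lemmas~\ref{l:griffiths} and~\ref{l:order} give $m^2\ge G_\infty>\frac1{128}$, so $m>\frac1{12}$. Thus $\E^+_\Lambda\sigma_u\ge\frac34m>\frac1{16}$. For $u\ne v$, the Griffiths inequalities give
\[
 2\E_\Lambda\sigma_u\sigma_v\ge\E^+_\Lambda\sigma_u\;\E^+_\Lambda\sigma_v>\tfrac1{256}.
\]
Now apply Lemma~\ref{l:counts}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:coulomb}]
By Lemmas~\ref{l:counts}(a) and~\ref{l:griffiths}, $\rho(x)=\frac1{32}\sum_{e\ni0}\sum_{f\ni x}G(e,f)$ for $x\ne0$. The theorem follows from Lemmas~\ref{l:decay} and~\ref{l:order}, with $\rho_\infty=\frac98G_\infty$.
\end{proof}

\section{Random balanced orientations}\label{s:random}

Choose a balanced orientation of $E_\Lambda$ uniformly at random. At each vertex of $\Lambda$, independently match the three entering edges to the three leaving edges uniformly at random. This divides $E_\Lambda$ into directed trails, each of which is closed or has both ends outside $\Lambda$. It is the three-dimensional version of the mirror model with loop weight 2 studied in~\cite{Ryan}.

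\begin{theorem}\label{t:trails}
For every finite $\Lambda$ and every $e\in E_\Lambda$, the trail through $e$ leaves $\Lambda$ with probability at least $\frac1{12}$.
\end{theorem}
\begin{proof}
The quantity $Z\,\E^+_\Lambda\sigma_e=Z\langle S_e\rangle_0$ counts the markings in which $e$ is the only edge that is not ordinary. Fix a pairing of the half-edges at every vertex of $\Lambda$. If the trail through $e$ is closed, no such marking is compatible with the pairing. Otherwise the compatible ones are as numerous as the compatible balanced orientations. Every marking is compatible with $6^{|\Lambda|}$ pairings, so the probability in question is $\E^+_\Lambda\sigma_e\ge m$.
\end{proof}

\begin{theorem}\label{t:dipolar}
The limit $D(e,f):=\lim_{\Lambda\uparrow\Z^3}\E\,j_ej_f$ exists, and
\[
 \limsup_{|e-f|\to\infty}\,|e-f|^3\,|D(e,f)|>0 .
\]
\end{theorem}
\begin{proof}
For $e\ne f$, we have $\E j_ej_f=\langle R_eR_f\rangle_0$. This is a signed sum over spins on half-edges, in which the two halves of an edge disagree just at $e$ and $f$. Flip the spins along a fixed path between the midpoints of $e$ and $f$. This preserves the parity at every vertex, so it expresses $\langle R_eR_f\rangle_0$ as the $\E^+_\Lambda$-expectation of a fixed function of finitely many spins. Hence the limit exists.

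For $v\in\Z^2$, put $e_v:=e_0+v$, and define
\[
 a_v:=\max(0,1-\|v\|_\infty/n),\qquad h_v:=a_v-a_{v+(2n,0)} .
\]
Take a large $\Lambda$ symmetric about $x_3=-\frac12$. For matrices inserted on the edges $e_v$, we have $\langle\,\cdot\,\rangle_0=\Omega\trans(\,\cdot\,)\Omega$, where $\Omega$ is a real unit vector obtained by integrating over one side. Since $FR-RF=2iS$, the Cauchy--Schwarz inequality gives
\[
 \Bigl|\sum_va_vh_v\,\E^+_\Lambda\sigma_{e_v}\Bigr|
 \le\Bigl\|\sum_va_vR_{e_v}\Omega\Bigr\|\;\Bigl\|\sum_vh_vF_{e_v}\Omega\Bigr\| .
\]
By~\eqref{rotate}, the square of the last factor is
\[
 \E^0_\Lambda\Bigl(\sum_vh_v\sigma_{e_v}\Bigr)^2\le2\sum_{u,v}h_uh_vG_\Lambda(e_u,e_v).
\]
Since $\sum_vh_v=0$, Lemma~\ref{l:decay} shows that this is $O(n^3)$ in the limit. Also $\sum_va_vh_v\,\E^+_\Lambda\sigma_{e_v}$ tends to $m\sum_va_v^2$, which has order $n^2$. Therefore, for some $c>0$,
\begin{equation}\label{flux}
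 \sum_{u,v}a_ua_v\,D(e_u,e_v)\ge cn .
\end{equation}

Suppose that $D(e,f)=o(|e-f|^{-3})$. The sum $\sum_vD(e_0,e_v+\ell\eps_3)$ then converges absolutely and tends to zero as $\ell\to\infty$. It is independent of $\ell$, because the net flow out of a horizontal square of vertices is zero and the sides of a large square contribute negligibly. So it vanishes for $\ell=0$, and the left side of~\eqref{flux} equals
\[
 -\frac12\sum_{u,v}(a_u-a_v)^2D(e_u,e_v)
 =O\Bigl(\sum_v\min(n^2,|v|^2)\,|D(e_0,e_v)|\Bigr)=o(n).
\]
This is a contradiction.
\end{proof}

\section{Appendix}

The two lemmas in this section do not depend on the earlier results.

\subsection{The half-plane property}

A polynomial has the \textit{half-plane property} if it is identically zero, or has no zero with all variables in the open right half-plane. This property is preserved by partial differentiation, and by giving a variable a value in the closed half-plane. By rotation, the same holds for the upper half-plane. See~\cite{COSW} or~\cite[Lemma~2.4]{Wagner}. Part (a) below is a routine consequence; a related statement about zeros is used in~\cite{BBC}.

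\begin{lemma}\label{l:hpp}\leavevmode
\begin{itemize}\itemsep=0pt
\item[(a)] Attach pendant half-edges to a finite graph so that every vertex has degree 6. Let $v(a)$ be the vertex of the half-edge $a$. Then
\[
 \int\prod_{xy}\cos(\theta_x-\theta_y)\prod_a\bigl(\cos\theta_{v(a)}+t_a\sin\theta_{v(a)}\bigr)\,d\theta
\]
has the half-plane property in the variables $t_a$.
\item[(b)] Let $\Psi$ be a real polynomial with the half-plane property and degree at most one in each variable, identified with its vector of coefficients. Suppose that each $M_v$ is either $F$ or of the form
\[
 L(y):=\mat{1&-iy\\iy&y^2},\qquad y\in\mathbb R .
\]
Then $\Psi\trans\bigl(\bigotimes_vM_v\bigr)\Psi\ge0$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $z_v:=e^{2i\theta_v}$ and $\zeta_a:=(1+it_a)/(1-it_a)$. Up to a constant, the integral in (a) is $\prod_a(1-it_a)$ times the coefficient of $\prod_vz_v^3$ in
\[
 \prod_{xy}(z_x+z_y)\prod_a(z_{v(a)}+\zeta_a).
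\]
This product has no zero with all variables in the open upper half-plane. The coefficient is extracted by differentiating and setting $z=0$, so it has the same property or vanishes identically. Since $\operatorname{Re}t_a>0$ implies $\operatorname{Im}\zeta_a>0$, part (a) follows.

For (b), let $U$ be the set of $v$ with $M_v=F$, and write $M_v=L(y_v)$ otherwise. Obtain $\Phi_\pm$ from $\Psi$ by setting $t_v=\pm iy_v$ for all $v\notin U$. The required quantity is the coefficient of $\prod_{v\in U}t_v$ in $\Pi:=\Phi_+\Phi_-$.

The polynomial $\Pi$ is real, has the half-plane property, and is nonnegative on the positive orthant. These three properties pass to each partial derivative. Indeed, give all variables but one positive values. The resulting real polynomial is either zero, or is positive on $(0,\infty)$ with all its roots in the closed left half-plane, so its coefficients are nonnegative. By induction, all derivatives of $\Pi$ are nonnegative on the positive orthant, and hence at the origin.
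\end{proof}

\subsection{Two integrals}

\begin{lemma}\label{l:integrals}
Let $K:\Z^2\to[0,\infty)$ be summable and invariant under the symmetries of the square. With $A$ and $B$ as in~\eqref{ABdef}, and $dk$ the uniform probability measure on $(-\pi,\pi]^2$,
\[
 \int_{|k_2|<|k_1|}\bigl(A(k)\hat K(k)+B(k)\hat K(k_2,0)\bigr)\,dk
 \le0.1183\,K(0)+0.0984\sum_{v\ne0}K(v).
\]
\end{lemma}
\begin{proof}
Write $(t,u)$ for $(k_1,k_2)$, and put $c:=\cos(t/2)$ and $s:=\sin(t/2)$. By symmetry, the left side is $\sum_{y,z}K(y,z)\,\omega(y,z)$, where
\[
 \omega(y,z):=\frac1{\pi^2}\int_0^\pi\!\!\int_0^t
 \Bigl(A\,\frac{\cos yt\cos zu+\cos zt\cos yu}2+B\,\frac{\cos yu+\cos zu}2\Bigr)du\,dt .
\]

We claim that $\omega(y,z)\le\omega(1,0)$ for $(y,z)\ne(0,0)$. We can assume that $y\ne0$. If $h\ge0$ is integrable and nonincreasing on $(0,\pi)$, then
\begin{equation}\label{monotone}
 \Bigl|\int_0^\pi h(t)\cos yt\,dt\Bigr|\le\int_0^\pi h(t)\cos t\,dt,
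\end{equation}
because $h$ is a mixture of indicators of intervals $(0,a)$, and $|\sin ya|\le|y|\sin a$. Extend $A$ from the triangle $u<t$ to $(0,\pi)^2$ symmetrically. The extension is nonincreasing in each variable, since $c^2(1/s-c^2)$ has derivative $4s(1-s^2)-1-s^{-2}<0$ with respect to $s$. So~\eqref{monotone} applies to the term containing $A$. It also applies to the term containing $B$, since $\int_u^\pi B\,dt$ is nonincreasing in $u$. This proves the claim.

It remains to evaluate $\omega(0,0)$ and $\omega(1,0)$. We have $4A=(h_1-h_2)\cos^2\frac u2$ and $4B=h_3\cos^2\frac u2$, where
\[
 h_1:=c^2/s,\qquad h_2:=c^4,\qquad h_3:=(c^3+c^4)/(2s).
\]
The inner integrals are
\begin{align*}
 \int_0^t\cos^2\tfrac u2\,du&=\tfrac12t+\tfrac12\sin t,\\
 \int_0^t\cos^2\tfrac u2\;\frac{\cos t+\cos u}2\,du&=\tfrac18t+\tfrac14t\cos t+\tfrac14\sin t+\tfrac38\sin t\cos t,\\
 \int_0^t\cos^2\tfrac u2\;\frac{1+\cos u}2\,du&=\tfrac38t+\tfrac12\sin t+\tfrac18\sin t\cos t .
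\end{align*}
Let $\kappa=0.9159655\ldots$ be Catalan's constant. From $\int_0^\pi(t/s)\,dt=8\kappa$ and $\int_0^\pi(tc/s)\,dt=2\pi\log2$, we obtain the following integrals of products over $(0,\pi)$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccc}
 &t&t\cos t&\sin t&\sin t\cos t\\\hline
 h_1&8\kappa-4&8\kappa-\frac{52}9&\frac83&\frac85\\
 h_2&\frac{3\pi^2}{16}-1&\frac{\pi^2}8-\frac89&\frac23&\frac13\\
 h_3&4\kappa+\pi\log2-\frac\pi4-\frac{22}9&\text{not needed}&\frac{3\pi}8+\frac{16}{15}&\frac\pi4+\frac{16}{21}
\end{array}
\]
Therefore
\begin{align*}
 4\pi^2\omega(0,0)&=6\kappa+\frac{\pi\log2}2+\frac\pi{16}-\frac{3\pi^2}{32}-\frac{107}{90}=4.6667\ldots,\\
 4\pi^2\omega(1,0)&=\frac{9\kappa}2+\frac{3\pi\log2}8+\frac\pi8-\frac{7\pi^2}{128}-\frac{1147}{1260}=3.8810\ldots,
\end{align*}
so $\omega(0,0)<0.1183$ and $\omega(1,0)<0.0984$.
\end{proof}

\end{document}
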